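# A priori bounds imply local connectivity of the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mandelbrot set is locally connected at every infinitely renormalizable parameter with a priori bounds. No condition is imposed on the combinatorics, and the bounds are assumed only for the one polynomial in question. In particular, the Mandelbrot set is locally connected at all of its real points. The main step is a transversality estimate for primitive renormalizations that depends only on the modulus, and not on the period.

## 1. Introduction

Let $f_c(z)=z^2+c$ and let $\mathcal M$ be the Mandelbrot set. "MLC at $c$" means that $\mathcal M$ is locally connected at $c$. A *copy* is a small Mandelbrot set $M\subsetneq\mathcal M$. It has a period $n\ge2$ and a straightening homeomorphism $\chi_M:M\to\mathcal M$. For $c\in M$, let $\operatorname{mod}(c,M)$ be the supremum of $\operatorname{mod}(D\setminus\overline{D'})$ over all quadratic-like restrictions $f_c^n:D'\to D$ with critical point $0$ and connected Julia set.

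An infinitely renormalizable parameter $c$ lies in infinitely many copies. List all of them as $M_1\supsetneq M_2\supsetneq\cdots$, with periods $n_k$ and relative periods $q_k=n_k/n_{k-1}$, where $n_0=1$. Put
$$X(c)=\bigcap_k M_k .$$
We call $c$ *rigid* if $X(c)=\{c\}$. Rigidity implies MLC at $c$ (see [CS, Prop. 4.3]). We say that $c$ has *a priori bounds* if $\inf_k\operatorname{mod}(c,M_k)>0$.

### Previous results

Yoccoz proved MLC at the parameters that are not infinitely renormalizable [H]. Jiang [J] constructed a set of infinitely renormalizable parameters, dense in $\partial\mathcal M$, at which MLC holds.

Two general criteria are known.

* Lyubich [L1] proved that $c$ is rigid if *all* parameters of $X(c)$ have a priori bounds and the combinatorics satisfies the *secondary limbs condition*.
* Kahn, Kapiamba and Lyubich [KKL, Theorem B] proved rigidity for every family of *primitive* types that has beau (eventually uniform) bounds and *bounded puzzle Teichmüller diameter*.

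Bounds, and with them MLC, are known for high type under the secondary limbs condition [L1], bounded primitive type [K], primitive types away from the main molecule [KL], all bounded types [DL2], and parabolically bounded primitive types [KKL]. Several satellite classes were treated by other methods [Le, CS, DL1].

### New results

We remove the combinatorial hypotheses from these criteria, and we need bounds for only one map.

**Theorem A.** *Every infinitely renormalizable parameter $c$ with a priori bounds is rigid. In particular, $\mathcal M$ is locally connected at $c$.*

**Corollary B.** *$\mathcal M$ is locally connected at every point of $[-2,1/4]$, and at every point of $\chi_M^{-1}([-2,1/4])$ for every copy $M$.*

Every neighborhood of a point of $\partial\mathcal M$ contains a copy, so Corollary B implies Jiang's theorem. Real parameters of bounded type are covered by [DL2], and those with finitely many period-doubling levels by [KL]. For the remaining real parameters I know of no proof in the literature, although [KKL] indicates that the methods of those papers can be combined.

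The main new ingredient is the following.

**Theorem C.** *For all $\mu,\varepsilon>0$ there is $\delta>0$ with the following property. Let $M$ be a primitive copy of any period, and let $X\subset M$ be a continuum containing a point $c$ with $\operatorname{mod}(c,M)>\mu$. If $\operatorname{diam}\chi_M(X)<\delta$, then $\operatorname{diam}X<\varepsilon$.*

Theorem C also applies when most levels are uncontrolled.

**Corollary D.** *Suppose there are levels $k_i$ such that $M_{k_i}$ is primitive, $\inf_i\operatorname{mod}(c,M_{k_i})>0$, and $q_{k_i+1}\to\infty$. Then $c$ is rigid, whatever happens at the other levels.*

The bounded-type case of Theorem A is due to Dudko and Lyubich, and we use their theorem. Theorem C and Corollary D do not depend on it. We do not prove the full MLC conjecture, since some parameters have no a priori bounds.

**Method.** We show that the renormalized quadratic family crosses the hybrid classes at a definite angle (§5), and hence over a definite range (§6). Deducing transversality from cancellation in pushed-forward quadratic differentials is an idea that goes back to Thurston's contraction principle and to work of Tsujii [T], Levin and Epstein. For real combinatorics, a related uniformity is part of Lyubich's hyperbolicity theorem [L3], which we do not use. The construction of nice domains in §4 follows an idea of Rivera-Letelier [R]. The comparison of small Julia sets in §3 is modeled on arguments of McMullen [Mc1].

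## 2. Reduction to Theorem C

### 2.1. Quoted results

A *qc vector field* is a continuous function whose distributional $\bar\partial$-derivative is bounded. We write $\|\cdot\|_{\infty,N}$ for the supremum norm on $N$.

**(F1) Copies** [DH, Mi, Mc1]. Two copies are nested or disjoint, and there are finitely many of each period. The map $\chi_M$ sends the copies strictly inside $M$ bijectively to the copies in $\mathcal M$, dividing periods by the period of $M$. Any two renormalizations of $f_c$ of the same period have the same filled Julia set.

If $M$ is primitive of period $n$, then for every $c\in M$ the $n$ small filled Julia sets are disjoint, and they depend upper semicontinuously on $c\in M$. If a level $M_k$ is satellite, then $q_k$ of the small filled Julia sets of that level have a common point.

**(F2) Compactness** [DH, Mc1, Mc2]. Quadratic-like maps with connected Julia set and modulus at least $\mu$ form a compact family up to affine conjugacy. The straightening $\chi$ is continuous on quadratic-like maps with connected Julia set.

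**(F3) Hybrid classes have codimension one** [L2, §4]. Let $g(z)=g(0)+z^2+O(z^3)$ be quadratic-like, with connected filled Julia set $K$. A holomorphic germ $v$ near $K$ is *horizontal* if
$$v=\gamma\circ g-g'\gamma\quad\text{near }K$$
for a qc vector field $\gamma$ with $\bar\partial\gamma=0$ a.e. on $K$. Among normalized maps, the hybrid class of $g$ is a complex submanifold of codimension one, and its tangent space consists of the horizontal germs.

Explicitly, there is a linear functional $\ell$ on the germs $v$ near $K$ with $v'(0)=v''(0)=0$ such that:

* $\ell$ is bounded with respect to $\|\cdot\|_{\infty,N}$ for each neighborhood $N$ of $K$;
* $\ell(v)=0$ if and only if $v$ is horizontal;
* for arbitrarily small $N$, we have $\ell(\tilde g-g)=o(\|\tilde g-g\|_{\infty,N})$ as $\tilde g\to g$ through normalized maps hybrid equivalent to $g$.

**(F4) Yoccoz's theorem** [H, S]. If $x\in\mathcal M$ is not infinitely renormalizable, then a separation line separates it from any other given point of $\mathcal M$. Such a line meets $\mathcal M$ either in one point, or in an arc that lies in one hyperbolic component apart from its endpoints.

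**(F5) The Decoration Theorem** [D, PR]. For a copy $M$ and $\varepsilon>0$, only finitely many components of $\mathcal M\setminus M$ have diameter at least $\varepsilon$. The closure of each component meets $M$ in one point.

**(F6) Bounded type** [DL2]. If $(q_k)$ is bounded, then $c$ is rigid.

**(F7) Real maps** [LS, LY]. Every real infinitely renormalizable parameter has a priori bounds.

### 2.2. Two lemmas

Call a copy *maximal* if it lies in no larger copy. Maximal copies are pairwise disjoint.

**Lemma 1.** *The diameters of the maximal copies tend to $0$ as their periods tend to $\infty$.*

*Proof.* Otherwise there are distinct maximal copies $N_i$, of diameter at least some $\varepsilon>0$, converging in the Hausdorff metric to a nondegenerate continuum $Z\subset\mathcal M$.

A separation line meets at most two maximal copies, so it cannot separate two points of $Z$. By (F4), every point of $Z$ is infinitely renormalizable. Thus $Z$ is covered by the countably many disjoint maximal copies. By Sierpiński's theorem on continua, it lies in one of them, say $M$.

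By (F5), infinitely many $N_i$ lie in a single component of $\mathcal M\setminus M$. Then $Z$ lies in the intersection of $M$ with the closure of this component. That intersection is a point, a contradiction. ∎

The following notation is used throughout. Let $F$ be $f_c$ or a linear conjugate of it. Let $F^n:D'\to D$ be a quadratic-like restriction with critical point $0$; its Julia set may be disconnected. Since $F$ is two-to-one on $D'$, the map $F^{n-1}:F(D')\to D$ is conformal. For $1\le j\le n$, let $\psi_j:D\to F^j(D')$ be the inverse of $F^{n-j}$. Then
$$\psi_n=\mathrm{id},\qquad F\circ\psi_j=\psi_{j+1}\ \ (j<n),\qquad F=\psi_1\circ F^n\ \text{ on }D'. \tag{1}$$
The map $\psi_j$ conjugates $F^n|D'$ to $F^n|\psi_j(D')$. So $\psi_j(0)$ is the only critical point of $F^n$ in $\psi_j(D')$, and it is simple. It follows that
$$\psi_i(0)\notin\psi_j(D')\quad\text{for }i\ne j. \tag{2}$$
Indeed, otherwise $\psi_i(0)=\psi_j(0)$. The orbit of this point would hit $0$ at both times $n-i$ and $n-j$, making it a multiple critical point of $F^n$.

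**Lemma 2.** *If a level $M_k$ is satellite and $\operatorname{mod}(c,M_k)>\mu$, then $q_k\le Q(\mu)$.*

*Proof.* Let $K_j\ni\psi_j(0)$ be the small filled Julia sets. The modulus bound gives $\kappa=\kappa(\mu)>0$ such that $\psi_j(D')$ contains the $(\kappa\operatorname{diam}K_j)$-neighborhood of $K_j$. By (2),
$$\operatorname{dist}(\psi_i(0),K_j)\ge\kappa\operatorname{diam}K_j\qquad(i\neq j).$$
If $K_i$ meets $K_j$, the left side is at most $\operatorname{diam}K_i$.

Consider the $q_k$ sets with a common point, and let $r$ be their largest diameter. All their diameters are at least $\kappa r$. So their points $\psi_i(0)$ are $\kappa^2r$-separated and lie in a disc of radius $r$. This bounds $q_k$. ∎

### 2.3. Deduction of the other results from Theorem C

*Proof of Corollary D.* The set $\chi_{M_{k_i}}(X(c))$ lies in a maximal copy of period $q_{k_i+1}$. By Lemma 1 its diameter tends to $0$. Theorem C, applied to the continuum $X(c)$, gives $\operatorname{diam}X(c)=0$. ∎

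*Proof of Theorem A.* By (F6) we may assume that $q_{k_i}\to\infty$ for some increasing sequence $k_i$. By Lemma 2, all satellite levels have relative period at most some $Q$. So the levels $k_i$ are eventually primitive. For large $i$, let $p_i$ be the last primitive level strictly before $k_i$. By Theorem C it suffices to show that $\operatorname{diam}\chi_{M_{p_i}}(X(c))\to0$ along a subsequence.

Put $N_i=\chi_{M_{p_i}}(M_{k_i-1})$. This is $\mathcal M$ itself, or a copy of depth $k_i-1-p_i$ all of whose relative periods are at most $Q$. Such copies form a finitely branching tree.

If the depths tend to infinity along a subsequence, then $\operatorname{diam}N_i\to0$ along it, by (F6) and König's lemma.

Otherwise $N_i=N$ is constant along a subsequence. Then $\chi_{M_{p_i}}(M_{k_i})$ is the image of a maximal copy of period $q_{k_i}$ under the fixed homeomorphism $\chi_N^{-1}$, where $\chi_{\mathcal M}=\mathrm{id}$. Its diameter tends to $0$ by Lemma 1. ∎

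*Proof of Corollary B.* By Yoccoz's theorem only infinitely renormalizable parameters matter. The real ones are rigid by (F7) and Theorem A. By (F1), $X(\chi_M^{-1}(a))=\chi_M^{-1}(X(a))$, so their tunings are rigid too. ∎

## 3. Setup for Theorem C, and separation

Suppose Theorem C fails. From now on $k$ indexes a sequence of counterexamples. Thus there are primitive copies $M_k$ of periods $n=n_k$, continua $X_k\subset M_k$, and points $c_k\in X_k$ with
$$\operatorname{mod}(c_k,M_k)>\mu,\qquad \operatorname{diam}X_k\ge\varepsilon,\qquad \operatorname{diam}\chi_{M_k}(X_k)\to0. \tag{3}$$

Put $\lambda=\lambda_k(c)=(f_c^{n-1})'(c)$. Wherever $\lambda\ne0$, in particular at $c_k$, define
$$F_{k,c}(z)=\lambda f_c(z/\lambda),\qquad G_{k,c}(z)=F_{k,c}^{\,n}(z)=G_{k,c}(0)+z^2+O(z^4).$$
By (F2) we may assume that the renormalizations $G_{k,c_k}$ converge to an even quadratic-like map $g$ with connected filled Julia set $K$. Let $\ell$ be the functional of (F3) for $g$.

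Fix a smooth Jordan range $D_0$ of a quadratic-like restriction of $g$. Call the discs $g^{-i}(D_0)$, $i\ge2$, *standard*. They are symmetric about $0$ and shrink to $K$.

If $D$ is standard and $G=G_{k,c}$ is close to $g$ on $\overline D$, then $G$ restricts to a quadratic-like map $D'_G\to D$, with $D'_G$ close to $g^{-1}(D)$. **The notation $G^{-j}$ always refers to this restriction, while $F^{-t}$ denotes the full preimage.** At $c=c_k$, for large $k$, this is a restriction of the given renormalization, so it has the same filled Julia set.

Let $k$ range over an infinite set of indices. Call a sequence of parameters $(a_k)$ *admissible* if there are connected sets $\Gamma_k\subset\{\lambda_k\neq0\}$ containing $a_k$ and $c_k$, and a neighborhood $N$ of $K$, such that
$$\sup_{c\in\Gamma_k}\|G_{k,c}-g\|_{\infty,N}\to0 .$$
The parameters $a_k$ need not belong to $\mathcal M$. Until the end of §5 we fix an admissible sequence and write $F=F_{k,a_k}$ and $G=G_{k,a_k}$.

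**Lemma 3.** *There is a standard disc $D\Subset N$ such that $\psi_1(D),\dots,\psi_n(D)$ are pairwise disjoint for all large $k$.*

*Proof.* Start with any standard $D\Subset N$. By (1), it suffices to show that $\psi_j(D)\cap D=\emptyset$ for $0<j<n$ after shrinking $D$.

If this fails, then along a subsequence $\psi_j(x_k)=y_k$, where $0<j=j(k)<n$ and $x_k,y_k$ approach $K$. Apply $F,F^2,\dots,F^n$ to this equation and use (1). For every $i$ we obtain an index $i'\ne i$ and an equation $\psi_i(y_k')=\psi_{i'}(x_k')$, with $x_k',y_k'$ approaching $K$.

Choose $i$ to maximize $|\psi_i'(0)|$. Let $A_k$ be the affine map with $A_k\psi_i(0)=0$ and $(A_k\psi_i)'(0)=1$. By Koebe's theorem we may assume that $A_k\psi_i\to p$ and $A_k\psi_{i'}\to\tilde p$ on $D$. Here $p$ is univalent, $\tilde p$ is univalent or constant, and
$$Z=p(K)\cap\tilde p(K)\neq\emptyset.$$
By (2), $\tilde p(0)\notin p(K)$. Hence $\tilde p$ is univalent and $\tilde p(0)\ne p(0)$.

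For $m=1,2$ put $\Omega_m=p(g^{-m}D)\cap\tilde p(g^{-m}D)$. Then $\Omega_2\Subset\Omega_1$, and all components of these sets are simply connected. On $\Omega_1$ the maps $A_kGA_k^{-1}$ converge to
$$h=pgp^{-1}=\tilde pg\tilde p^{-1}.$$
The map $h:\Omega_2\to\Omega_1$ is proper. It has no critical point, since a critical point would equal both $p(0)$ and $\tilde p(0)$.

The compact set $Z\subset\Omega_2$ is forward invariant under $h$ and meets only finitely many components of $\Omega_1$. So an orbit in $Z$ visits some component $O$ twice. Pulling back along this orbit gives an inverse branch of an iterate $h^r$ that maps $O$ compactly into itself. Hence $h^r$ has a repelling fixed point
$$z_*=p(x)=\tilde p(\tilde x),$$
where $x,\tilde x\in K$ are repelling fixed points of $g^r$.

For large $k$, the points $x,\tilde x$ continue to repelling fixed points $x(c),\tilde x(c)$ of $G_{k,c}^r$, depending continuously on $c\in\Gamma_k$. Then $\psi_{i,c}(x(c))$ and $\psi_{i',c}(\tilde x(c))$ are continuous families of simple fixed points of $F_{k,c}^{nr}$. They coincide at $a_k$, by Hurwitz's theorem at $z_*$. Their coincidence set is open and closed in $\Gamma_k$, so they coincide at $c_k$. Thus two small filled Julia sets of $f_{c_k}$ intersect, contradicting primitivity. ∎

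Fix this $D$. For $0<j<n$ we have
$$F^{-1}(\psi_{j+1}(D))=\psi_j(D)\sqcup-\psi_j(D).$$
By Lemma 3 and the symmetry of $D$, each disc $-\psi_j(D)$ with $0<j<n$ is disjoint from all the discs $\psi_i(D)$.

## 4. Nice domains of definite size

The critical orbit of $G$ may eventually leave $D$, and we know nothing about it afterwards. We therefore construct an expanding metric that does not involve the postcritical set.

Let $\zeta:D\setminus K\to\{1<|\zeta|<R\}$ be conformal, with $K$ corresponding to the unit circle. Put $y=\log|\zeta|$, extended by $0$ on $K$, and let $B(t)=\{y<t\}$. For small $t>0$ these are symmetric Jordan discs. By the maximum principle there is $\theta<1$ with
$$y\le\theta\,(y\circ g)\quad\text{on }g^{-1}(D). \tag{4}$$

For small $b>0$, form a Riemann surface $S$ by attaching $n$ collars $\{e^{-b}<|\zeta|<R\}$ to $\mathbb C\setminus\bigcup_j\psi_j(K)$. The $j$-th collar is attached by $\zeta\circ\psi_j^{-1}$. Let $\rho$ be the hyperbolic metric of $S$. On each collar put $Y=\log|\zeta|+b$. We claim that
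$$\rho=(1+o(1))\frac{|d\zeta/\zeta|}{Y}\quad\text{as }Y\to0,\ \text{ uniformly in }k,\ j,\ b. \tag{5}$$

The upper bound follows by comparison with the hyperbolic metric of the collar.

For the lower bound, fill in $\infty$ and the other $n-1$ ends. Map the resulting disc conformally onto $\{|w|>1\}\cup\{\infty\}$, fixing $\infty$. With $u=\log|w|$, the Schwarz lemma gives $\rho\ge|\nabla u|/u$. In the coordinate $\log\zeta$, the function $u$ is positive and harmonic on the strip $0<Y<\log R$, and it vanishes on $Y=0$. The Poisson formula in a half-disc gives $Y\partial_Yu/u\to1$ uniformly. This proves (5).

Put $W=\overline{B(b)}$ and $\mathcal W=\bigcup_j\psi_j(W)$.

**Lemma 4.** *If $b$ is small enough, then for all large $k$ we have $F^*\rho>\rho$ at every $z\in\mathbb C$ with $z,F(z)\notin\mathcal W$.*

*Proof.* Remove from $S$ the discs $-\psi_j(W)$, $0<j<n$, and the part $|\zeta|\le e^b$ of the $n$-th collar. Call the remaining connected surface $\Omega$. It contains every $z$ as in the statement.

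For large $k$, $G^{-1}(K)\subset B(b)$. So $F$ defines a locally conformal map $\Omega\to S$. It sends collar $j$ to collar $j+1$ by the identity in $\zeta$, for $0<j<n$. The function $u=\log(F^*\rho/\rho)$ satisfies $\Delta u=\rho^2(e^{2u}-1)$. We examine its boundary behavior.

* At $\infty$, $u\to0$ by the asymptotics of a cusp. At the ends of the collars $0<j<n$, $u\to0$ by (5).

* On $-\psi_j(\partial W)$, use the coordinate given by $-\psi_j$. Then $\rho\le\rho_D$, while $F^*\rho\ge\frac13\rho_{D\setminus K}$ by (5). Here $\rho_D$ and $\rho_{D\setminus K}$ are the hyperbolic metrics of these domains. So $u>0$ there if $b$ is small.

* On $\partial W$, the map $F$ is given in the collar coordinates by $\zeta G\zeta^{-1}$. Its limit $\zeta g\zeta^{-1}$ extends analytically across the unit circle. By (4), its derivative on the circle has modulus $m\ge1/\theta$. By (5), for small $b$ and then large $k$, the ratio $F^*\rho/\rho$ on $\partial W$ is as close as we wish to
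$$\frac{m/(mb+b)}{1/(2b)}=\frac{2m}{m+1}\ge\frac2{1+\theta}>1 .$$

The equation for $u$ excludes a negative minimum, so $u\ge0$. The strong maximum principle gives $u>0$. ∎

Call a closed forward invariant set *expanding* if $|(F^t)'|\ge C\kappa^t$ on it for all $t\ge0$, with $C>0$ and $\kappa>1$. These two constants may depend on $k$.

**Proposition 5.** *There are an integer $s\ge1$ and discs $B^-\Subset B\Subset B^+$ of the form $B(t)$, all independent of $k$, with the following property. For large $k$ there is a simply connected domain $V=-V$ such that:*

1. *$B\subset V\subset B^+$, and $U:=G^{-s}(V)\subset B^-$;*
2. *$V$ is nice, that is, $F^t(\partial V)\cap V=\emptyset$ for all $t\ge0$;*
3. *the set of points whose $F$-orbits avoid $U$ is expanding.*

*Proof.* **Constants.** By (5), we can choose $y_0$ so that, whenever $b\le t_1<t_2\le y_0$, a path crossing $\psi_j(\{t_1<y<t_2\})$ has $\rho$-length at least $\frac12\log(t_2/2t_1)$. Let $B^+=B(y_0)$. Choose $L$ so that any two points of $B^+$ are joined within $B^+$ by a path of $\rho_D$-length at most $L$.

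Choose $y_1$ with $\frac12\log(y_0/2y_1)>L$, and put $B=B(y_1)$ and $B^-=B(y_1/2)$. Choose $s$ with $\theta^sy_0<y_1/2$. Finally, choose $b$ so small that Lemma 4 applies, $W\subset g^{-s}(B^-)$, and $\frac12\log(y_1/2b)>L$. For large $k$,
$$G^{-1}(B)\subset B,\qquad G^{-s}(B^+)\subset B^-,\qquad G(0)\in W\subset G^{-s}(B). \tag{6}$$

**Claim.** *The component $O_m$ of $\bigcup_{t\le m}F^{-t}(B)$ containing $B$ lies in $B^+$, for every $m\ge0$.*

We use induction on $m$; the case $m=0$ is clear. Let $z\in O_m\setminus\overline B$. Join $z$ to a point $x\in\partial B$ by a path $\Sigma\subset O_m\setminus B$. Let $t\ge1$ be the first time at which $F^t(\Sigma)$ meets $B$. Then $F^t(\Sigma)\subset O_{m-t}\subset B^+$.

Follow $F^t(\Sigma)$ backwards along the chain $\psi_{n-1}(B^+),\dots,\psi_1(B^+)$. Suppose it does not leave this chain.

* If $t<n$, then $\Sigma\subset\psi_{n-t}(D)$, contradicting $x\in D$.
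* If $t\ge n$, then $F^{t-n}(\Sigma)$ meets $G^{-1}(B)\subset B$, contradicting the choice of $t$.

Hence $F^{i_0}(\Sigma)\subset E_{i_0}:=-\psi_j(B^+)$ for some $0\le i_0<t$ and $0<j<n$.

For $i\le i_0$, the point $F^i(x)$ lies outside $\bigcup_l\psi_l(B)$. Otherwise its orbit would follow this chain until it entered $B$. That cannot happen before time $t$, so the orbit would still be in the chain at time $i_0$, which is false. Therefore every planar path from $F^i(x)$ to $\mathcal W$ has $\rho$-length greater than $L$.

For $i<i_0$, let $E_i$ be the component of $F^{-1}(E_{i+1})$ containing $F^i(\Sigma)$. We show by downward induction that:

* $E_i$ is simply connected and avoids $\mathcal W$;
* each point of $E_i$ is joined to $F^i(x)$ within $E_i$ by a path of $\rho$-length at most $L$.

For $i_0$ this follows from the Schwarz lemma. Suppose it holds for $i+1$. The critical value $F(0)=\psi_1(G(0))$ lies in $\mathcal W$, so $F:E_i\to E_{i+1}$ is conformal. Lift a path of length at most $L$, starting at $F^i(x)$. By Lemma 4, the lift has length at most $L$ up to its first contact with $\mathcal W$. So it makes no contact, and the induction continues.

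Thus $z\in E_0$ is joined to $x\in\partial B$ by a path of length at most $L$. By the choice of $y_1$, $z\in B^+$. The Claim follows.

**The domain.** Let $O=\bigcup_mO_m$. It is a component of $\mathcal O=\bigcup_tF^{-t}(B)$. Let $V$ be the union of the interiors of all Jordan curves in $O$. Then $V$ is simply connected and symmetric, and $\partial V\subset\partial O$. Property 1 follows from the Claim and (6).

Suppose $x\in\partial V$ and $F^t(x)\in V$, so that $t\ge1$. Enclose $F^t(x)$ by a Jordan curve in $O$ that avoids the critical values of $F^t$. Let $\Delta\ni x$ be the component of the preimage of its interior. Then $\partial\Delta$ is a Jordan curve in $\mathcal O$.

If $\partial\Delta$ meets $O$, it lies in $O$, and so $x\in V$, which is false. Otherwise $O\subset\Delta$, so $V\subset\Delta$ and $F^t(V)\subset V$. This is impossible, because $B$ contains a repelling periodic point of $G$. Property 2 follows.

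By (6), $W\subset U$. So the closed set in property 3 avoids $\mathcal W$. By Lemma 4, $F$ expands $\rho$ uniformly on its compact subsets. Near $\infty$, $F$ expands the Euclidean metric. Property 3 follows. ∎

## 5. Uniform transversality

A dot denotes $\partial/\partial c$ at $c=a_k$. Put $V^j=G^{-j}(V)$, so that $U=V^s$. For fixed $j$ and large $k$, this is a simply connected neighborhood of $K$. Niceness gives $V^1\subset V$, and hence $V^{j+1}\subset V^j$.

### 5.1. A vector field and a pairing

Let $\Lambda$ be the set of points whose orbits avoid $V$. It is symmetric and contains $\partial V$. Fix $J\ge3s$ and let $\Lambda_J=F^{-Jn}(\Lambda)\supset\Lambda$. For large $k$ we have $G^J(0)\in V$, so $0\notin\Lambda_J$. By Proposition 5, $\Lambda_J$ is expanding.

An expanding set moves holomorphically and equivariantly with $c$. Indeed, in the original coordinate the displacement $d$ must solve
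$$d\circ f-f'd=(c-a_k)+d^2,\qquad f=f_{a_k}.$$
The operator on the left has the bounded right inverse $e\mapsto-\sum_{t\ge0}(e\circ f^t)/(f^{t+1})'$. So the contraction principle gives a small bounded solution, holomorphic in $c$. Expansivity makes $z\mapsto z+d(z)$ injective.

Extend this motion to $\mathbb C$ by the $\lambda$-lemma [Sl], and differentiate it in the normalized coordinate. We get a qc vector field $\alpha$ on $\mathbb C$, of growth $O(|z|\log|z|)$, such that on $\Lambda_J$
$$\alpha(z)=\frac{\dot\lambda}{\lambda}z-\lambda\sum_{t\ge1}\frac1{(F^t)'(z)},\qquad\quad \partial_c(F^t)=\alpha\circ F^t-(F^t)'\alpha. \tag{7}$$

We have $\bar\partial\alpha=0$ a.e. on $\Lambda_J$. Near each escaping point of $\Lambda_J$, the series in (7) is holomorphic. The non-escaping points of $\Lambda_J$ form a compact expanding subset of the Julia set, which has zero area.

For a measurable set $E$, write
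$$I_E(H)=\int_EH\,\bar\partial\alpha,\qquad\|H\|_E=\int_E|H|,$$
with integrals taken with respect to area. We also write $\varphi^*H=(H\circ\varphi)(\varphi')^2$. We use the following standard fact.

**(∗)** *Let $O$ be bounded and open, and let $\xi$ be a qc vector field near $\overline O$ that vanishes on $\partial O$. Then $\int_OH\bar\partial\xi=0$ for every integrable holomorphic $H$ on $O$.*

To see this, put $\delta(z)=\operatorname{dist}(z,\partial O)$, so that $|\xi|=O(\delta\log(1/\delta))$. Integrate by parts against Ahlfors' cutoffs. These tend to $1$, have compact support in $O$, and have gradients at most $1/(m\delta\log(1/\delta))$, with $m\to\infty$.

Define
$$\tau=\tau_k=\sup\{|I_V(H)|:\ H\text{ holomorphic on }V,\ \|H\|_V\le1\}<\infty.$$
By (∗), $I_V$ depends only on $\alpha|\partial V$. So $I_V$ and $\tau$ do not depend on $J$ or on the extension of the motion.

A *tile* is a domain $E$ with $\partial E\subset\Lambda_J$ that is mapped conformally onto $V$ by an iterate $F^t$. Let $\varphi_E:V\to E$ be the inverse map. On $\partial E$, the field $\alpha$ agrees with $(\alpha\circ F^t-\partial_cF^t)/(F^t)'$. By (∗) and a change of variables,
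$$I_E(H)=I_V(\varphi_E^*H) \tag{8}$$
for integrable holomorphic $H$ on $E$.

Call a set $A$ *tiled* if it is a disjoint union of tiles and a subset of $\Lambda_J$. If $H$ is integrable on $A$ and holomorphic on its tiles, then (8) gives
$$|I_A(H)|\le\tau\|H\|_A. \tag{9}$$

Since $V$ is nice, simply connected and contains the critical point, we have the following tilings.

* The plane $\mathbb C$ is tiled by the components of the domain of the first entry map to $V$, including $V$ itself. The remainder is $\Lambda$.
* The set $V\setminus V^1$ is tiled by the non-central components of the domain of the first return map to $V$.
* For $j<J$ and large $k$, the set $V^j\setminus V^{j+1}$ is tiled by the $G^j$-preimages of the tiles of $V\setminus V^1$. This uses that the critical values of $G^j|V^j$ lie in $V^1$.

### 5.2. The number $\tau$ controls all velocities

**Lemma 6.** *We have $\tau>0$, and the following hold with constants independent of $k$.*

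1. *There is a qc vector field $\beta$ with $\beta=\alpha$ on $\Lambda$, $|\bar\partial\beta|\le\tau$, and $|\beta|\le C_r\tau$ on $\{|z|\le r\}$.*
2. *$|\dot G|\le C\tau$ on $\overline V$.*
3. *If $0<j<n$ and $|F^j(0)|\le r$, then $|\partial_c(F^j(0))|\le C_r\tau$.*

*Proof.* Let $Q$ be a rational function with simple poles, all in $\Lambda$, and $Q=O(z^{-3})$ at $\infty$. By (9), $|I_{\mathbb C}(Q)|\le\tau\|Q\|_{\mathbb C}$. By the Hahn–Banach theorem there is a measurable $\nu$ with $|\nu|\le\tau$ and $I_{\mathbb C}(Q)=\int Q\nu$ for all such $Q$.

Let $\beta_0$ be the solution of $\bar\partial\beta_0=\nu$ that vanishes at $0$ and $1$ and is $O(|z|\log|z|)$ at $\infty$. It is $O(\tau)$ on bounded sets. Apply Stokes' formula with $Q=1/\prod_{i=1}^3(z-z_i)$, where $z_i\in\Lambda$. It shows that all second divided differences of $\alpha-\beta_0$ vanish on $\Lambda$. So $\alpha-\beta_0$ is affine on $\Lambda$.

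By (7), $\alpha$ is odd on $\Lambda$. Hence $\alpha=\beta_1+az$ on $\Lambda$, where $\beta_1$ is the odd part of $\beta_0$ and $a\in\mathbb C$. If $\tau=0$, then $\alpha$ is linear near $\infty$, contrary to (7).

On $\partial V$, equation (7) gives
$$\dot G-a(G-zG')=\beta_1\circ G-G'\beta_1=O(\tau).$$
The left side is a polynomial, so it is $O(\tau)$ on $V\supset B$. By the normalization of $G$, its $z^2$-coefficient is $a$. Hence $a=O(\tau)$. This proves parts 1 and 2, with $\beta=\beta_1+az$.

For part 3, note that $F^j(0)=\psi_j(G(0))$ and that $\psi_j$ omits $0$. By Koebe's theorem, $\psi_j$ and $\psi_j'$ are bounded on $\overline{B^+}$ in terms of $r$. Since $\psi_j(\partial V)\subset\Lambda$, equation (7) gives
$$\dot\psi_j=\beta\circ\psi_j-\psi_j'\beta=O(\tau)$$
on $\partial V$. The bound $\dot\psi_j=O(\tau)$ extends to $V$ by the maximum principle. Finally,
$$\partial_c(F^j(0))=\dot\psi_j(G(0))+\psi_j'(G(0))\,\dot G(0)=O(\tau).\qquad∎$$

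### 5.3. The main estimate

By Lemma 6, the functions $\dot G/\tau$ form a normal family on $B$.

**Proposition 7.** *Every subsequential limit $v$ of $\dot G/\tau$ satisfies $\ell(v)\ne0$.*

*Proof.* Pass to the subsequence. Divide $\alpha$, $\beta$ and all parameter derivatives by $\tau$, so that $\tau=1$ and $\dot G\to v$ on $B$. Suppose $\ell(v)=0$. By (F3), $v=\gamma\circ g-g'\gamma$ on a neighborhood $N_0\subset B$ of $K$, where $\gamma$ is a qc vector field with $\bar\partial\gamma=0$ a.e. on $K$.

Choose $H=H_k$, holomorphic on $V$, with $\|H\|_V=1$ and $|I_V(H)|\to1$.

**Step 1. Replacing $H$ by a normal family.** We construct holomorphic functions $\widehat H=\widehat H_k$ on $B$, locally bounded uniformly in $k$, such that
$$\|\widehat H\|_U\le1,\qquad I_U(\widehat H)=I_V(H). \tag{10}$$

Let $\mathcal RH=\sum_E\varphi_E^*H$, summed over the tiles of $V\setminus U$. By (8),
$$I_V(H)=I_U(H)+I_V(\mathcal RH). \tag{11}$$
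Let $\mathcal F_i$ be the set of compositions of $i$ of these maps $\varphi_E$, with $\mathcal F_0=\{\mathrm{id}\}$. Put $\mathcal F=\bigcup_i\mathcal F_i$.

The sets $T_i=\bigcup_{\varphi\in\mathcal F_i}\varphi(V)$ decrease. Points of $\bigcap_iT_i$ have bounded orbits that avoid $U$. By Proposition 5(3), this intersection has zero area. So $\|\mathcal R^iH\|_V\le\|H\|_{T_i}\to0$.

The sets $\varphi(U)$, $\varphi\in\mathcal F$, are pairwise disjoint. Iterating (11) therefore gives (10) with
$$\widehat H=\sum_{i\ge0}\mathcal R^iH=\sum_{\varphi\in\mathcal F}\varphi^*H.$$

It remains to bound this series. Let $\Delta_0\Subset B$ be a fixed disc about $0$ that lies in $U$ for all large $k$. Let $z$ range over a compact subset of $B$, and let $u\in\Delta_0$. The hyperbolic distance in $V$ between $z$ and $u$ is at most a constant $L_1$. The same holds for $\varphi(z)$ and $\varphi(u)$.

Let $\rho_V$ be the hyperbolic density of $V$. Let $h(x)$ be the integral of $|H|$ over the hyperbolic ball of radius $L_1+1$ about $x$. The mean value inequality and Koebe's theorem give
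$$|\varphi^*H(z)|\le C\,h(\varphi u)\,\rho_V(\varphi z)^2|\varphi'(z)|^2\le C'\,h(\varphi u)\,\rho_V(\varphi u)^2|\varphi'(u)|^2 .$$
Average over $u\in\Delta_0$ and sum over $\varphi$. The sets $\varphi(\Delta_0)$ are disjoint, so Fubini's theorem gives
$$\sum_{\varphi\in\mathcal F}|\varphi^*H(z)|\le C''\int_Vh\,\rho_V^2=C'''\,\|H\|_V.$$
All these constants are independent of $k$.

Passing to a subsequence, $\widehat H\to H_\infty$ locally uniformly on $B$.

**Step 2. Deep domains contribute little.** We claim that
$$\epsilon_J:=\limsup_{k\to\infty}|I_{V^J}(\widehat H)|\longrightarrow0\quad\text{as }J\to\infty. \tag{12}$$

For a vector field $\xi$, put $\mathcal L_m\xi=(\xi\circ G^m-\partial_cG^m)/(G^m)'$. Away from the critical points of $G^m$, we have $|\bar\partial\mathcal L_m\xi|=|\bar\partial\xi|\circ G^m$.

For each $j$, fix a smooth function $0\le\omega_j\le1$ that vanishes near $K$ and equals $1$ outside a compact subset of $g^{-j}(B)$. For large $k$, it equals $1$ on $\partial V^j$ and vanishes near the critical points of $G^j$ in $\overline{V^j}$.

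Fix $p$ with $g^{-p}(B^+)\Subset N_0$. Near $\overline{V^p}$ define
$$\xi=\omega_p(\mathcal L_p\beta-\gamma).$$
By Lemma 6, $|\bar\partial\xi|$ is bounded on $V^p$ uniformly in $k$. For $J=p+m\geq 3s$ with $m\ge1$, define near $\overline{V^J}$
$$\tilde\alpha=\frac{\xi\circ G^m}{(G^m)'}+\gamma+\omega_J(\mathcal L_m\gamma-\gamma).$$
For large $k$, the first and third terms vanish near $K$ and near the critical points of $G^m$. So $\tilde\alpha$ is a qc vector field, and $\bar\partial\tilde\alpha=0$ a.e. on $K$.

By (7), $\xi=\alpha-\gamma$ on $\partial V^p$. Hence $\tilde\alpha=\mathcal L_m\alpha=\alpha$ on $\partial V^J$.

By the chain rule and the identity for $v$, we have $\partial_cG^m\to\gamma\circ g^m-(g^m)'\gamma$ uniformly near $g^{-J}(\overline{B^+})$. Thus $\mathcal L_m\gamma-\gamma\to0$ uniformly on $\overline{V^J}\cap\operatorname{supp}\omega_J$ as $k\to\infty$. Consequently, on $V^J$,
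$$|\bar\partial\tilde\alpha|\le\sup|\bar\partial\xi|+3\sup|\bar\partial\gamma|+o(1)\le C$$
for large $k$, with $C$ independent of $J$.

The functions $\widehat H$ are uniformly bounded on $B^-\supset V^J$. By (∗) we may compute $I_{V^J}$ with $\tilde\alpha$ in place of $\alpha$. This gives
$$\epsilon_J\le C'\operatorname{area}\big(g^{-J}(D)\setminus K\big),$$
which tends to $0$. This proves (12).

**Step 3. Cancellation.** Put $A=V^s\setminus V^{2s}$ and $A'=V^{2s}\setminus V^{3s}$. The map $G^s:A'\to A$ is an unbranched covering that takes tiles conformally to tiles. Let $\phi$ range over its local inverse branches. By (8) and (9),
$$|I_{A\cup A'}(\widehat H)|=\Big|I_A\Big(\widehat H+\sum_\phi\phi^*\widehat H\Big)\Big|\le\Big\|\widehat H+\sum_\phi\phi^*\widehat H\Big\|_A .$$

Fix a disc $\Delta\Subset g^{-s}(B\setminus\overline{B^-})$. It lies in $A$ for large $k$. The right side above is therefore at most $\|\widehat H\|_{A\cup A'}-\delta_k$, where
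$$\delta_k=\int_\Delta\Big(|\widehat H|+\sum_\phi|\phi^*\widehat H|-\Big|\widehat H+\sum_\phi\phi^*\widehat H\Big|\Big)\ge0 .$$
Apply (9) also to $V^{3s}\setminus V^J$. For each fixed $J$, as $k\to\infty$,
$$1-o(1)\le|I_U(\widehat H)|\le\|\widehat H\|_U-\delta_k+|I_{V^J}(\widehat H)|.$$
By (10) and (12), it follows that $\|\widehat H\|_U\to1$ and $\delta_k\to0$.

Since $U\subset B^-\Subset B$, the first limit shows that $H_\infty\not\equiv0$.

The second limit gives equality in the triangle inequality on $\Delta$. So for an inverse branch $\phi$ of $g^s$, the meromorphic function $\phi^*H_\infty/H_\infty$ is positive real almost everywhere on $\Delta$. It is therefore a constant $\kappa>0$. By analytic continuation,
$$H_\infty=\kappa\,(H_\infty\circ g^s)\,\big((g^s)'\big)^2\quad\text{on }g^{-s}(B).$$
Let $z_0<\infty$ be the number of zeros of $H_\infty$ in $K$, counted with multiplicity. Counting zeros in $K$ on both sides gives
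$$z_0=2^sz_0+2(2^s-1),$$
which is impossible. ∎

## 6. Proof of Theorem C

We now integrate the infinitesimal estimate.

Apply Lemma 3 to the admissible sequence $a_k=c_k$. Since $F^j(0)=\psi_j(G(0))$, there is $d>0$ such that
$$\operatorname{dist}(F_{k,c_k}^j(0),K)\ge2d\qquad(0<j<n,\ k\text{ large}).$$
For $0<\eta\le1$ and large $k$, let $\Gamma_k(\eta)$ be the component containing $c_k$ of the set
$$\big\{c:\ \lambda\ne0,\ \ \|G_{k,c}-g\|_{\infty,K}\le\eta,\ \ \operatorname{dist}(F_{k,c}^j(0),K)\ge d\ \text{ for }0<j<n\big\}.$$

If $|c|>2$, then $|G_{k,c}(0)|=|\lambda f_c^n(0)|\ge|c|$. So all the sets $\Gamma_k(\eta)$ lie in one fixed disc. They are compact, because $|\lambda c|=|F_{k,c}(0)|\ge d$ keeps $\lambda$ away from $0$.

**Lemma 8.** *There is a neighborhood $N_1$ of $K$ such that*
$$\sup_{c\in\Gamma_k(\eta)}\|G_{k,c}-g\|_{\infty,N_1}\to0\quad\text{as }\eta\to0,\ k\to\infty .$$

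*Proof.* Take a standard disc $D$ within distance less than $d$ of $K$. Let $c\in\Gamma_k(\eta)$ with $\eta$ small. Then $D$ contains $G(K)$ and contains no critical value of $F^{n-1}$. Let $\psi$ be the inverse branch of $F^{n-1}$ on $D$ with $\psi(G(0))=F(0)$, and put $\Psi=\lambda(\psi-F(0))$.

The map $\Psi$ is univalent. It satisfies $\Psi(G(z))=z^2$ on the component of $\{z:G(z)\in D\}$ containing $K$. In particular, $\Psi$ has value $0$ and derivative $1$ at $G(0)$. By Koebe's theorem, these maps form a normal family with univalent limits.

As $\eta\to0$, every limit satisfies $\Psi_\infty(g(z))=z^2$ on $K$, and hence on $g^{-1}(D)$. So $G(z)=\Psi^{-1}(z^2)\to g(z)$ locally uniformly on $g^{-1}(D)$. ∎

Define the holomorphic function $\Phi_k(c)=\ell(G_{k,c}-G_{k,c_k})$ on $\{\lambda\ne0\}$. Its derivative is $\Phi_k'=\ell(\partial_cG_{k,c})$.

**Lemma 9.** *There are $\eta,C>0$ such that, for large $k$ and all $c\in\Gamma_k(\eta)$,*
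$$\Phi_k'(c)\ne0,\qquad\|\partial_cG_{k,c}\|_{\infty,K}\le C|\Phi_k'(c)|,$$
*and $|\partial_c(F_{k,c}^j(0))|\le C|\Phi_k'(c)|$ whenever $0<j<n$ and $\operatorname{dist}(F_{k,c}^j(0),K)\le3d$.*

*Proof.* Otherwise, along a subsequence, there are $\eta_k\to0$ and points $a_k\in\Gamma_k(\eta_k)$ at which the conclusion fails with constants $C_k\to\infty$. By Lemma 8, $(a_k)$ is admissible. By Lemma 6, the velocities in question are $O(\tau_k)$. By Proposition 7, along a further subsequence $\Phi_k'(a_k)/\tau_k\to\ell(v)\neq0$. This is a contradiction. ∎

Choose a neighborhood $N\Subset N_1$ of $K$ as in (F3), and a standard disc $D_*\Subset N$. By Lemma 8 we may decrease $\eta$ so that the following holds for large $k$. All the maps $G_{k,c}$ with $c\in\Gamma_k(\eta)$, and all their limits, are uniformly bounded on $N_1$ and restrict to quadratic-like maps onto $D_*$.

**A parameter disc of definite size.** Fix $r>0$ with $Cr<\min(\eta/2,d)$. Take $k$ so large that $\|G_{k,c_k}-g\|_{\infty,K}<\eta/2$.

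Lift a radius of the disc $\{|t|<r\}$ under $\Phi_k$, starting from $c_k$. While the lift stays in $\Gamma_k(\eta)$, Lemma 9 gives
$$\|G_{k,c}-g\|_{\infty,K}<\eta/2+Cr<\eta,\qquad\operatorname{dist}(F_{k,c}^j(0),K)\ge2d-Cr>d.$$
So the lift cannot leave the compact set $\Gamma_k(\eta)$, on which $\Phi_k'\ne0$. It therefore continues along the whole radius. We obtain a univalent map
$$\sigma_k:\{|t|<r\}\to\Gamma_k(\eta),\qquad\sigma_k(0)=c_k,\qquad\Phi_k\circ\sigma_k=\mathrm{id}.$$
Both $\sigma_k$ and $G_{k,\sigma_k(t)}|N_1$ are uniformly bounded. By the Schwarz lemma there is $C_1$, independent of $k$, such that
$$|\sigma_k(t)-c_k|\le C_1|t|,\qquad\|G_{k,\sigma_k(t)}-G_{k,c_k}\|_{\infty,N_1}\le C_1|t|. \tag{13}$$

**The continuum crosses this disc.** Let $0<r'<\min(r,\varepsilon/(2C_1))$. By (3) and (13), $X_k$ is not contained in $\sigma_k(\{|t|\le r'\})$. By the boundary bumping lemma for continua, there is a continuum $Y_k\subset\{|t|\le r'\}$ with $\sigma_k(Y_k)\subset X_k$ that contains $0$ and a point $t_k$ with $|t_k|=r'$.

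Consider the set of $t\in Y_k$ for which the quadratic-like restriction of $G_{k,\sigma_k(t)}$ onto $D_*$ has connected Julia set. This set is closed and contains $0$.

It is also open in $Y_k$. At such a $t$, the filled Julia set is the rescaled small filled Julia set associated with $M_k$, by (F1). By upper semicontinuity, the latter set stays in the domain of the restriction for nearby $t\in Y_k$, and it contains the critical orbit.

So the set is all of $Y_k$. In particular, the restriction of $G_{k,\sigma_k(t_k)}$ has connected Julia set, and its straightening belongs to $\chi_{M_k}(X_k)$.

**The contradiction.** Pass to a subsequence along which $G_{k,\sigma_k(t_k)}\to\tilde g$ uniformly on $N$. Since $\operatorname{diam}\chi_{M_k}(X_k)\to0$, (F2) gives $\chi(\tilde g)=\chi(g)$. So $\tilde g$ is hybrid equivalent to $g$. By construction and (13),
$$|\ell(\tilde g-g)|=r',\qquad\|\tilde g-g\|_{\infty,N}\le C_1r'.$$
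Here $r'$ can be arbitrarily small, while $C_1$ is fixed. This contradicts the last assertion of (F3).

Theorem C follows, and with it Theorem A and Corollaries B and D. ∎
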